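\documentclass[12pt]{article}

\title{Entire curves of order zero in Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{warning}[thm]{Warning}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddb}{\partial\bar\partial}

\begin{document}

\maketitle

\begin{abstract}
We study curves of genus 0 in Calabi-Yau manifolds, allowing the map one
essential singularity.

On a projective Calabi-Yau manifold with finite fundamental group, every
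holomorphic disc is a limit of Zariski dense entire curves whose Nevanlinna
characteristic is bounded by a power of $\log r$. As a consequence, any
finite set of points of a simply connected Calabi-Yau threefold lies on an
entire curve of order zero. Among projective manifolds with $c_1=0$, Zariski
dense entire curves of order less than 2 exist exactly when the fundamental
group is finite.
\end{abstract}

\section{Notation, definitions and results}\label{sec: results}

Curves in a Calabi-Yau threefold have expected dimension 0. Bryan and
Pandharipande \cite{BP} found the structure of the contribution of a rigid
curve to Gromov-Witten theory. Their theory begins with a curve which is
given. In genus 0, it is an open problem whether every simply connected
Calabi-Yau threefold contains a curve at all, see \cite{Div}. We prove that
genus 0 curves exist in abundance if one very mild essential singularity is
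permitted. The argument works in every dimension.

Let $D(r)\subset\C$ be the open disc of radius $r$, and let $D=D(1)$. The
symbol $\oint$ denotes the average over a circle. A \textbf{lift} of a
holomorphic map $g$ to $X\subset\P^N$ is a holomorphic map $F$ to
$\C^{N+1}\setminus 0$ which represents $g$.

\begin{definition}
The characteristic and the order of an entire curve $g:\C\to X$ with lift $F$
are
\[
T_g(r)=\oint_{|z|=r}\log|F|-\log|F(0)|,\qquad
\limsup_{r\to\infty}\frac{\log T_g(r)}{\log r}.
\]
\end{definition}

The map $g$ extends to $\P^1$ if and only if $T_g(r)=O(\log r)$. A
non-constant entire curve in a complex torus has order at least 2.

\begin{theorem}\label{thm: main}
Let $X$ be a connected projective manifold with $c_1(X)=0$ in
$H^2(X,{\mathbb R})$ and with finite fundamental group. Let $f$ be a
holomorphic map from a neighborhood of $\overline D$ to $X$. Let
$\Sigma\subset D$ be a finite subscheme, and let $\epsilon_0>0$. There exists
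an entire curve $g:\C\to X$ satisfying:
\begin{enumerate}
\item[(i)] $g$ is within distance $\epsilon_0$ of $f$ on $\overline D$, and
$g|_\Sigma=f|_\Sigma$,
\item[(ii)] $g(\C)$ is Zariski dense,
\item[(iii)] $T_g(r)=O\big((\log r)^{a}\big)$ for some $a<\infty$.
\end{enumerate}
\end{theorem}

The point of the theorem is the growth estimate (iii). A finite subset of $X$
lies on an irreducible curve, and hence on a holomorphic disc. We conclude:

\begin{cor}\label{cor: points}
Every finite subset of a simply connected projective Calabi-Yau threefold
lies on a Zariski dense entire curve of order zero.
\end{cor}

The growth of entire curves also detects the fundamental group.

\begin{cor}\label{cor: pi1}
For a connected projective manifold $X$ with $c_1(X)=0$ in
$H^2(X,{\mathbb R})$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\pi_1(X)$ is finite,
\item[(ii)] $X$ contains a Zariski dense entire curve of order zero,
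\item[(iii)] $X$ contains a Zariski dense entire curve of order less than 2.
\end{enumerate}
\end{cor}

Indeed, if $\pi_1(X)$ is infinite, a finite \'etale cover of $X$ maps onto an
abelian variety of positive dimension \cite{Beau}. A Zariski dense entire
curve lifts to the cover and has non-constant projection. Hence (iii) implies
(i).

\begin{warning}{\em
We do not solve the problem of rational curves. That would require $a=1$,
which is incompatible with Zariski density when $\dim X>1$. Our exponent $a$
is large, and we allow it to depend on the data of Theorem~\ref{thm: main}.}
\end{warning}

Campana and Winkelmann \cite{CW} construct dense entire curves of order zero
on rationally connected manifolds by smoothing chains of free rational
curves. A Calabi-Yau manifold has no free rational curves. The same authors
prove that a non-degenerate map $\C^n\to X$ of order less than 2 forces
rational connectedness \cite{CW2}. Corollary~\ref{cor: pi1} shows that the
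analogue for Zariski dense curves fails on every simply connected projective
Calabi-Yau manifold. Approximation by entire maps, with no control of growth,
holds on Oka manifolds. These include all K3 surfaces \cite{OK3} and certain
fibered Calabi-Yau threefolds \cite{ADGWX}.

We borrow one main tool. The second variation of an extremal disc along a
frame which is unitary on the boundary was used by OpenAI \cite{OAI} to prove
that compact hyperbolic K\"ahler manifolds have ample canonical bundle, see
also \cite{Iwai,LSWZ}. That theorem already provides one non-constant entire
curve in $X$.

Our proof has three parts. The curvature of the Ricci-flat metric makes the
second variation inequality strict (Section~\ref{sec: frames}). Second, a
generic $k$-jet allows us to hold the inner part of a disc of radius
$e^{O(\lambda)}$ and area $k^2\lambda$ in place with only $O(k)$ conditions
(Section~\ref{sec: relative}). The disc can then be enlarged, and its next
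Taylor coefficients made generic, at a cost in area of $O(k^2)$ per unit of
$\log r$ (Section~\ref{sec: extension}). In each round, $\log r$ and the area
are both multiplied by constants.

\section{Frames on Ricci-flat manifolds}\label{sec: frames}

After passing to the universal cover, we assume $X\subset\P^N$ is simply
connected of dimension $n>0$. Let $\omega$ be the Ricci-flat K\"ahler form in
the hyperplane class \cite{Yau}. The metric is real analytic, and there is a
parallel holomorphic $n$-form $\Omega$. Let $dA$ be Lebesgue measure on $\C$
divided by $\pi$. Lengths are normalized by $h^*\omega=|h'|^2dA$.

A \textbf{frame} along a holomorphic map $h$ is a holomorphic trivialization
$\sigma=(\sigma_1,\dots,\sigma_n)$ of $h^*T_X$ whose Gram matrix $H$ has
determinant 1. In particular, $\tr H\geq n$.

A \textbf{flat line} is a holomorphic map $h(z)=\exp_x(zv)$, with $|v|=1$,
for which $h'$ is parallel and $h^*T_X$ is flat. By analyticity, these
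conditions hold on $\C$ if they hold near $z=0$. They define a compact real
analytic subset of the unit tangent bundle. Let $X_0\subset X$ be its image.

\begin{lemma}\label{lem: flat}
$X_0\neq X$.
\end{lemma}

\textsc{Proof:} Otherwise, Sard's theorem provides a smooth unit vector field
$v$ on an open set for which all the maps $h_x(z)=\exp_x(zv(x))$ are flat
lines. Fix $x$ and a parallel unitary frame along $h_x$. The derivative of
$h_x$ in a real direction $a\in T_xX=\C^n$ is a holomorphic section
\[
J_a(z)=U(z)a+V(z)\bar a,\qquad U(0)=1,\quad V(0)=0.
\]
Differentiating $\nabla_zh_x'=0$ gives $J_a''=S\bar J_a$. Here, $S(z)$ is the
symmetric matrix obtained by inserting $h_x'$ twice in the curvature tensor.
So $U''=S\bar V$ and $V''=S\bar U$. By the symmetry of $S$, we have
$U^*U''=(V'')^t\,\bar V$. This identity polarizes to
\[
U(w)^*\,U''(z)=V''(z)^t\,\overline{V(w)}.
\]
Setting $w=0$ yields $U''=0$. Differentiating twice in $\bar w$ and setting
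$w=z$ then yields $V''=0$. Thus every $J_a$ is affine in $z$.

Consider the local coordinates $(y,t)\mapsto h_y(t)$, where $t$ is real and
$y$ runs over a transverse real hypersurface. The coefficients of the metric
are polynomials in $t$. Every complete contraction of covariant derivatives
of the curvature is therefore a rational function of $t$ along $h_y$, first
for small $t$ and then for all $t$ by analyticity. These functions are
bounded, so they have limits at infinity. Hence they are all constant along a
limit geodesic $\gamma$ of the geodesics $h_y(t+t_i)$ with $t_i\to\infty$.

Complete contractions separate the orbits of the orthogonal group. For each
$t$, there is thus a linear isometry $T_{\gamma(0)}X\to T_{\gamma(t)}X$ which
preserves all the covariant derivatives of the curvature. It extends to an
isometry of the simply connected analytic manifold $X$
\cite[Ch.~VI, \S\S6--7]{KN}. But the isometry group of $X$ is finite by
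Bochner's theorem. \qed

\vspace{10pt}
For a real function $\psi$ on $X$ and a frame $\sigma$, let
\[
\Theta=\tr H-n-\sum_i\ddb\psi(\sigma_i,\bar\sigma_i).
\]

\begin{proposition}\label{prop: gain}
There exist a smooth function $\psi$ and $\delta>0$ with the following
properties. For every frame, $\Theta\geq\frac12\tr H-n$. If $h$ is defined on
a unit square and $\sigma^{-1}h'$ is everywhere within $\delta$ of a constant
unit vector, then the average of $\Theta$ over the square is at least
$\delta$.
\end{proposition}

\textsc{Proof:} By Lemma~\ref{lem: flat}, there is a function $\psi_0$ with
$\tr\ddb\psi_0\leq-1$ on $X_0$. Consider a sequence $(h,\sigma)$ for which
$\sigma^{-1}h'$ tends uniformly to a unit vector and the average of $\tr H-n$
tends to 0. Then $H\to1$ and $|h'|^2\to1$ in $L^1$. No area concentrates, so
a subsequence of the maps and frames converges locally uniformly. The limit
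frame is holomorphic and unitary, hence parallel. The limit map is therefore
part of a flat line.

We obtain $\delta_0>0$ with the following property. If $\sigma^{-1}h'$ is
within $\delta_0$ of a unit vector, then either $\tr H-n$ has average at
least $\delta_0$, or $\sum\ddb\psi_0(\sigma_i,\bar\sigma_i)$ has average at
most $-\frac12$. The last sum is always $O(\tr H)$. A small positive multiple
of $\psi_0$ is the required function. \qed

\begin{lemma}\label{lem: frame}
A holomorphic map $h:D\to X$ of class $W^{1,4}$ has a frame of class
$W^{1,4}$ with $H=1$ on $\partial D$. Moreover,
\[
\|\sigma\|_\infty+\|\sigma^{-1}\|_\infty\leq C',\qquad
\|\nabla\sigma\|_{L^4}\leq C'\|h'\|_{L^4},
\]
where $C'$ depends only on upper bounds for the area and for the Green
potential of $|h'|^2$ in $D$.
\end{lemma}

\textsc{Proof:} By dilating $h$ and passing to a weak limit, we may assume
$h$ is smooth on $\overline D$. A holomorphic trivialization which is smooth
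on $\overline D$ and unitary on $\partial D$ then exists by Wiener-Masani
factorization, see \cite{Don}. The function $\Omega(\sigma_1,\dots,\sigma_n)$
has no zeros and has constant modulus on $\partial D$. Hence $\det H=1$. The
first estimate follows from $\ddb\log\tr H\geq-C|h'|^2$.

Let $\Gamma=\partial H\cdot H^{-1}$ be the connection matrix. Then
$|\bar\partial\Gamma|\leq C'|h'|^2$, and $z\Gamma$ is Hermitian on
$\partial D$. So $\Gamma$ is the sum of the Cauchy transform of
$\bar\partial\Gamma$ and a holomorphic term obtained from the transform by
reflection. By the Hardy-Littlewood-Sobolev inequality,
\[
\|\Gamma\|_{L^4}\leq C\|\bar\partial\Gamma\|_{L^{4/3}}
\leq C'\|h'\|_{L^2}\|h'\|_{L^4}.
\]
\qed

\section{Relative discs and generic jets}\label{sec: relative}

Fix $f$, $\Sigma$, and a small $\epsilon_0$. After enlarging and translating
the disc slightly, we assume $0\notin\Sigma$. Fix $\lambda_1\in(0,1]$ such
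that $f$ is holomorphic near $\overline D(e^{16\lambda_1})$.

Choose homogeneous coordinates $x_0,\dots,x_N$, all non-zero at $f(0)$, such
that $x_1/x_0,\dots,x_n/x_0$ are local coordinates on $X$ at $f(0)$. The
\textbf{$j$-jet} of a map $g$ with $g(0)=f(0)$ is its Taylor series modulo
$z^j$ in these local coordinates. Volumes of sets of jets refer to Lebesgue
measure on the coefficients which vary. All lifts satisfy $F_0(0)=1$.

We call a map $g$ \textbf{tame} if $g(0)=f(0)$ and $g$ satisfies
Theorem~\ref{thm: main}(i). Tame maps form a normal family on $D$. Their
local coordinates are uniformly bounded on a fixed disc $\overline D(r_0)$.

Constants $C,C_0,C_1,\dots$ depend only on the choices made so far. They do
\emph{not} depend on a large integer $\Lambda$ and a small number $\alpha>0$,
which will be chosen in Section~\ref{sec: construction}. Let
$\lambda\geq\lambda_1$, and let $k\geq\lambda^{10}$ be an integer. We always
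assume $k$ is large in terms of $\Lambda$, $\alpha$, and all the constants.
Set
\[
\rho_s=e^{s\lambda},\qquad A=k^2\lambda,\qquad k'=\Lambda k,\qquad
K=k'\lambda,\qquad \eta=\alpha^2\lambda_1^2/\lambda.
\]

A tame map on $D(\rho_{15})$ has
$T_g(\rho_{14})\leq C\lambda(1+\Area(g))$. The lift for which $|F|$ is
constant on $|z|=\rho_{14}$ is called \textbf{normalized}. It satisfies
\begin{equation}\label{eqn: lift}
\log|F|\leq C\lambda(1+\Area(g))\quad\text{on }D(\rho_{14}).
\end{equation}

We will use standard minimum modulus estimates in the following form.

\begin{lemma}\label{lem: cartan}
Fix $0\leq s''<s<s'\leq14$, and let $1\leq a\leq CA$. Let $u$ be holomorphic
on $D(\rho_{s'})$ with $|u|\leq e^{a\lambda}$ and
$|u(0)|\geq e^{-a\lambda}$.
\begin{enumerate}
\item[(i)] There are at most $Ca$ zeros $z_i$ of $u$ in $D(\rho_s)$. The
quotient of $u$ by $\prod\frac{z-z_i}{\rho_s}$ has modulus between
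$e^{-Ca\lambda}$ and $e^{Ca\lambda}$ on $D(\rho_{s''})$.
\item[(ii)] Every interval in $[0,s''\lambda]$ of length
$l\in[\eta,\lambda_1]$ contains $t\in k^{-5}\Z$ such that, whenever
$\big|\log|z|-t\big|\leq k^{-5}$,
\[
\log|u|\geq-Ca\big(\lambda+\log(1/l)\big),\qquad |zu'/u|\leq k^{5/2}.
\]
The same $t$ may be used for a bounded number of functions $u$.
\end{enumerate}
\end{lemma}

\textsc{Proof:} Part (i) follows from Jensen's formula and Harnack's
inequality. For (ii), discard the values of $t$ within $l/Ca$ of some
$t_i=\log|z_i|$. Average the sums $\sum\log^+(1/|t-t_i|)$ and
$\sum1/|t-t_i|$ over the remaining values. For most $t$, the sums are
$O(a+a\log(1/l))$ and $O(a\log(2a)/l)$. The latter is $o(k^{5/2})$. Moving
$t$ by $2k^{-5}$ does not affect these bounds. \qed

\vspace{10pt}
The circles $|z|=e^t$ of part (ii) are called \textbf{good} for $u$.

\begin{definition}\label{def: reference}
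A reference disc is a tame map $g^0$ of class $W^{1,4}$ on $D(\rho_{16})$, of
area at most $\alpha A/\Lambda^2$, together with at most $k^{1/10}$ circles
$\gamma_i$. The circles have radii $r_i\in[e^{\lambda_1/2},\rho_1]$ and are
good, with $l=\eta$, for the components of the normalized lift $F^0$. We
require $g^0$ to be within $\epsilon_0/2$ of $f$ on $\overline D(r_1)$.
\end{definition}

Fix a reference disc. Since $\alpha\log(1/\alpha)\leq1$, there is a constant
$C_0$ with $|F^0|\leq e^{C_0A\lambda}$ on $D(\rho_{14})$ and
$|F^0|\geq e^{-C_0A\lambda}$ on each $\gamma_i$. Let $M=\lceil C_1A\rceil$
with $C_1$ large, and let $j^M$ denote truncation modulo $z^M$. For vector
polynomials of degree less than $M$, define
\begin{equation}\label{eqn: norm}
\|U\|_0^2=\sum_i\oint_{\gamma_i}\frac{|U|^2}{|F^0|^2}
+e^{-2C_0A\lambda}\oint_{|z|=\rho_2}|U|^2.
\end{equation}
For a bounded holomorphic function $y$ on $D(\rho_2)$, we have
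\begin{equation}\label{eqn: mult}
\|j^M(yU)\|_0\leq2\sup|y|\cdot\|U\|_0.
\end{equation}
Indeed, the discarded tail gains a factor $e^{-M\lambda}$ on each $\gamma_i$.

\begin{definition}
A relative disc $(g,R,\beta,b)$ consists of:
\begin{enumerate}
\item[(i)] a tame holomorphic map $g:D(R)\to X$ of class $W^{1,4}$, with
$\rho_{15}\leq R\leq\rho_{17}$,
\item[(ii)] a polynomial $\beta$ with $\beta(0)=1$ and all zeros in
$1\leq|z|\leq\rho_4$,
\item[(iii)] a lift $F$ and a polynomial $b=\sum_{0<m<M}b_mz^m$, up to the
equivalence $(F,b)\sim(e^uF,b+j^Mu)$.
\end{enumerate}
\end{definition}

The zeros of $\beta$ will record bubbles, as the base points of a quasimap
do. Let $\nu$ be the uniform probability measure on
$\rho_6\leq|z|\leq\rho_7$. The quantities
\[
U=j^M(e^{-b}\beta F),\qquad
\phi_m=b_m-\int z^{-m}\log|\beta F|^2\,d\nu
\]
are independent of the lift. We measure the deviation from the reference disc
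by
\[
\Phi=e^{2k}\|U-j^MF^0\|_0^2+\sum_{k\leq m<M}\rho_2^{2m}|\phi_m|^2.
\]
The reference disc, with $F=F^0$, $\beta=1$, and $b=0$, has $\Phi\leq1$. A
relative disc is \textbf{small} if $\Area(g)+\deg\beta+\Phi\leq\alpha A$.

\begin{lemma}\label{lem: protect}
A small relative disc with normalized lift satisfies
\begin{equation}\label{eqn: protect}
\oint_{|z|=\rho_2}|b|^2\leq e^{Ck\lambda},\qquad
\oint_{\gamma_i}\frac{|e^{-b}\beta F-F^0|^2}{|F^0|^2}\leq e^{-k}.
\end{equation}
Consequently, $T_g(r_i)\leq T_{g^0}(r_i)+e^{-k/2}$. On
$\overline D(e^{-\eta}r_1)$, the polynomial $\beta$ has no zeros and $g$ is
within $e^{-k/3}$ of $g^0$.
\end{lemma}

\textsc{Proof:} Write $b=b_-+b_+$, where $b_-$ contains the terms of degree
less than $k$. Since $\int\big|\log|\beta F|\big|\,d\nu\leq CA\lambda$, the
$L^2$ norm of $b_+$ on $|z|=\rho_2$ is at most $2\sqrt A$. The functions
$u=\beta F_0$ and $w=e^{b_+}U_0$ equal 1 at the origin and are bounded by
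$e^{CA\lambda}$ on $D(\rho_{1.8})$. Since $u\equiv e^{b_-}w$ modulo $z^M$,
\[
b_-'uw-(u'w-uw')\equiv0\mod z^{M-1}.
\]
Choose a good circle $\gamma$ for $u$ and $w$ with radius in
$[\rho_{1.2},\rho_{1.4}]$. The polynomial $b_-'$ grows by a factor at most
$e^{k\lambda}$ between $\gamma$ and $|z|=\rho_{1.8}$. By the Schwarz lemma,
\[
|b_-'-u'/u+w'/w|\leq e^{CA\lambda-M\lambda/3}\,(1+\sup_\gamma|b_-'|)
\quad\text{on }\gamma.
\]
For $C_1$ large, we deduce $|b_-'|\leq k^3$ on $\gamma$, and the first
estimate follows.

Moreover, $\operatorname{Re}b_--\log|u/w|$ has oscillation at most 1 on
$\gamma$. Hence $|\operatorname{Re}b|\leq CA\lambda$ on $D(\rho_{1.2})$. By
the Schwarz lemma again, $e^{-b}\beta F-U$ and $F^0-j^MF^0$ are bounded by
$e^{CA\lambda-M\lambda/5}$ on $D(\rho_1)$. The second estimate now follows
from $\Phi\leq A$.

The bound for $T_g$ follows since $\oint_{\gamma_i}\log|\beta|\geq0$.
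Finally, on $\overline D(r_1)$, divide both $F^0$ and $e^{-b}\beta F$ by a
unit which turns $F^0$ into a lift close to a fixed lift of $f$. Cauchy's
formula gives the last two assertions. \qed

\vspace{10pt}
The functional $\Phi$ is very stiff. We must show that $\Phi$ nevertheless
does not resist variations which vanish at $O(k')$ suitable points. Let
$\|s\|$ denote the $L^2$ norm on $D(\rho_{11})$ of a section of $g^*T_X$.

\begin{theorem}\label{thm: generic}
There is a set of \textbf{generic} $k$-jets, depending on
$(k,\lambda,\Lambda)$ but not on the reference disc, with the following
properties.
\begin{enumerate}
\item[(i)] Among the $k$-jets extending a given $j$-jet, $1\leq j\leq k/2$,
the non-generic jets have volume at most $e^{(C-\Lambda)k^2\lambda}$.
\item[(ii)] Every small relative disc with generic $k$-jet admits an
effective divisor $Z$ in $D(\rho_8)\setminus0$ satisfying
\[
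\deg Z\leq Ck',\qquad\prod_{z\in Z}|z|\geq e^{-CK},
\]
and satisfying the following condition. Let $s$ be a holomorphic section of
$g^*T_X$ vanishing on $Z+(k+i)[0]$, where $i\geq0$. Let
$\theta=e^{CK-i\lambda}+e^{-k\lambda}$. Every holomorphic family $g_t$ with
derivative $s$ can be accompanied by holomorphic families $\beta_t$ and
$b_t$, with $\deg\beta_t$ constant, for which
\[
|\partial_t\Phi|\leq\theta\|s\|,\qquad
\partial_t\partial_{\bar t}\Phi\leq(\theta+\theta^2)\|s\|^2
\quad\text{at }t=0.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm: generic} is a quantitative analogue of the freeness of a
rational curve through a very general point. The proof is given in
Appendix~\ref{app: generic}.

\section{The extension of discs}\label{sec: extension}

We now define an energy. Let $\kappa>0$ be a small constant with $1/\kappa$
an integer, to be fixed in Lemma~\ref{lem: speed}. Let $L=k'/\kappa^2$ and
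$\kappa_1=k^{-10}$. Let $\chi(x)=1-(1-x)_+^3$. On the unit disc with
coordinate $\zeta$, define a weight and a probability measure by
\[
W=1+\kappa\chi\big(L(1-|\zeta|^2)\big)+\kappa_1(1-|\zeta|^2),\qquad
d\mu=L\chi'\big(L(1-|\zeta|^2)\big)\,dA.
\]
A direct calculation gives $1\leq W\leq3$ and
\begin{equation}\label{eqn: W}
-\partial W\,dA=\bar\zeta\,(\kappa\,d\mu+\kappa_1dA),\qquad
-\ddb W\,dA\geq\kappa L\,d\mu+\kappa_1dA.
\end{equation}
For a relative disc, let $h(\zeta)=g(R\zeta)$. With $\psi$ as in
Proposition~\ref{prop: gain}, let
\begin{align*}
E(h)&=\int_DW|h'|^2dA+\kappa L\int\psi(h)\,d\mu,\\
\F&=E(h)+\Phi+\tfrac12\deg\beta-C_2(k')^2\log(R/\rho_{16}).
\end{align*}
The constant $C_2$ is large in terms of $\kappa$. From now on, we require
\[
R\leq R_*=e^{16(1+c)\lambda},\qquad c=\frac{\alpha}{160\,C_2\Lambda^2}.
\]
The last term of $\F$ is then at least $-\alpha A/10$. Thus a relative disc
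with $\F\leq\alpha A/10$ is small and has $R>\rho_{15}$. For $\Lambda\geq20$,
the reference disc has $\F\leq\alpha A/100$.

\begin{theorem}\label{thm: extension}
Let $k\leq j\leq k'$. Let $c_0$ and $c_1$ be $j$-jets with the same generic
$k$-jet. Suppose they differ only in the coefficient of $z^{j-1}$, and by at
most $e^{-C_3K}$. If a relative disc with jet $c_0$ has
$\F<m\leq\alpha A/20$, then there is a relative disc with jet $c_1$, with
$R=R_*$, and with $\F<m+1$.
\end{theorem}

\textsc{Proof:} Let $c_x$, for $x\in[0,1]$, be the segment from $c_0$ to
$c_1$. For small $\epsilon>0$, we minimize
\begin{equation}\label{eqn: functional}
\F-x+\epsilon\int_D|h'|^4dA
\end{equation}
over all $x$ and all relative discs with jet $c_x$. The relevant discs are
small, so $b$ is bounded by Lemma~\ref{lem: protect}. Since $W^{1,4}$ embeds
compactly in $C^0$, a minimizer $h_\epsilon$ exists. As $\epsilon\to0$, the
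minimizers form a minimizing sequence for $\F-x$, and
$\epsilon\int|h_\epsilon'|^4\to0$. We will show that $R=R_*$ and $x=1$ along
a subsequence.

We may assume that $R$, $x$, $\beta$, $b$, and the normalized lifts converge.
We may also assume $h_\epsilon$ converges to a holomorphic map $h$, locally
uniformly away from a finite set.

\begin{lemma}\label{lem: strong}
We have $|h_\epsilon'|^2\to|h'|^2$ in $L^1(D)$.
\end{lemma}

\textsc{Proof:} Suppose the limit of the lifts vanishes to order $p$ at
$z_0$. Then area $p$ is lost at $z_0$, and $|z_0|\geq1$ by tameness. If
$|z_0|\leq\rho_3$, move the factor $(1-z/z_0)^p$ from the lift to $\beta$.
This leaves $\Phi$ unchanged and costs $p/2$ in $\F$. If $|z_0|>\rho_3$,
delete the factor and subtract its truncated logarithm from $b$. Then $U$ is
unchanged and $\phi_m$ changes by $O(p\rho_3^{-m})$. Since $m\geq k$, the
change in $\Phi$ is less than $p/4$.

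The restrictions of the modified limit to slightly smaller discs are relative
discs with the required jet. If any area were lost, in the interior or at the
boundary, they would lie below the infimum of $\F-x$. So no area is lost.
\qed

\vspace{10pt}
The same deletion shows that the polynomial $\beta$ of a minimizer has no
zeros outside $\overline D(\rho_3)$. Together with Lemma~\ref{lem: protect},
we see that the inequalities defining a relative disc are strict at the
minimizer. Only $R\leq R_*$ and $0\leq x\leq1$ can be equalities. Holomorphic
discs of class $W^{1,4}$ form a complex Banach manifold, whose tangent
vectors are the holomorphic sections of class $W^{1,4}$
\cite[Theorem 1.1]{For}. Evaluation on a finite subscheme is a submersion.
Hence we may vary the minimizer by any such section which respects the jet
conditions to first order.

By Lemma~\ref{lem: strong} and the mean value inequality for discs of small
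area, $(1-|\zeta|)|h_\epsilon'|$ is uniformly bounded. So are the Green
potentials of $|h_\epsilon'|^2$. The frames $\sigma_\epsilon$ of
Lemma~\ref{lem: frame} are therefore bounded, and we may assume they converge
locally uniformly to a frame $\sigma$ along $h$.

Consider a variation $s=\sigma_\epsilon p$ with $p$ bounded in $C^1$. The
first variation of $\int|h'|^4$ is at most
$C\|h'\|_{L^4}^3\|\nabla s\|_{L^4}$. The mixed second variation is at most
$C\int(|h'|^2|\nabla s|^2+|h'|^4|s|^2)$. By Lemma~\ref{lem: frame}, both are
$O(1+\int|h_\epsilon'|^4)$. The last term of (\ref{eqn: functional}) thus
disappears from the variational conditions as $\epsilon\to0$.

Let $Z_\epsilon$ be the divisor of Theorem~\ref{thm: generic}. Choose $i$
with $k'\leq i\leq Ck'$ for which $\theta\leq2e^{-k\lambda}$. Let
$B_\epsilon(\zeta)$ be the Blaschke product with zeros
$(Z_\epsilon+\Sigma+(k+i)[0])/R$. We may assume $B_\epsilon\to B$. The degree
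of $B$ is at most $Ck'$, and the zeros lie in $|\zeta|\leq e^{-\lambda_1}$.
Variations divisible by $B_\epsilon$ preserve all the jet conditions. Until
the end of Lemma~\ref{lem: speed}, the constants $C$ are independent of
$\kappa$.

\begin{lemma}\label{lem: stable}
If $y$ is holomorphic near $\overline D$ and divisible by $B$, then
\[
\kappa L\int|y|^2\Theta\,d\mu+\frac{\kappa_1}2\int_D|y|^2\tr H\,dA
\leq4n\int_D|y'|^2dA.
\]
\end{lemma}

\textsc{Proof:} We work with $h_\epsilon$ and $yB_\epsilon/B$ and then pass
to the limit. For a holomorphic family with derivative $s$, the K\"ahler
condition gives $\partial_t\partial_{\bar t}|h'|^2=\ddb|s|^2$. We sum over
$s=y\sigma_1,\dots,y\sigma_n$.

The function $u=|y|^2(\tr H-n)$ is non-negative and continuous, vanishes on
$\partial D$, and has integrable Laplacian. Its circular mean therefore has
non-positive derivative at the boundary. By Green's formula and
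(\ref{eqn: W}),
\[
\int W\,\ddb\big(|y|^2\tr H\big)\,dA
\leq3n\int|y'|^2dA-\kappa L\int u\,d\mu-\kappa_1\int u\,dA.
\]
The second variations of the $\psi$ term convert $u\,d\mu$ into
$|y|^2\Theta\,d\mu$. By Theorem~\ref{thm: generic}, the second variations of
$\Phi$ sum to at most $\frac{\kappa_1}2\int|y|^2\tr H\,dA$. The total is
non-negative at a minimum. We conclude using $\int|y|^2\leq\int|y'|^2$. \qed

\vspace{10pt}
Let $\mathcal H$ be the Hardy space of $\C^n$-valued functions on $D$, with
product $(\ ,\ )$. Since $\sigma$ is bounded,
\[
(p,q)_*=(p,q)+\kappa\int\langle\sigma p,\sigma q\rangle\,d\mu
\]
is an equivalent product. Consider the holomorphic function
$P=\sigma^{-1}\zeta h'$. Integration by parts, using (\ref{eqn: W}) and the
boundary condition $H_\epsilon=1$, shows that the first variation of $E$
along $\sigma_\epsilon p$ converges to
\begin{equation}\label{eqn: first}
E'(p)=(p,P)_*+\kappa_1\int\langle\sigma p,\zeta h'\rangle\,dA
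+\kappa L\int\partial\psi(\sigma p)\,d\mu.
\end{equation}
Here $p$ is holomorphic near $\overline D$, and $(p,P)$ is computed from the
Taylor coefficients. The boundary term is justified since
$H_\epsilon-1=O((1-|\zeta|)^{1/2})$ and $h_\epsilon'\in L^4$.

Let $\Xi$ be the unique element of the finite dimensional space
$\mathcal H\ominus B\mathcal H$ which is congruent to $P$ modulo $B$.

\begin{lemma}\label{lem: speed}
If $\kappa$ is a sufficiently small constant, then $P\in\mathcal H$ and
\[
\|P\|_*+\|\Xi\|_*\leq CL/\kappa.
\]
\end{lemma}

\textsc{Proof:} Since $\Theta\geq-n$, Lemma~\ref{lem: stable} with $y=B$
gives
\begin{equation}\label{eqn: Bsigma}
\int_D|B|^2\tr H\,dA\leq CL/\kappa_1.
\end{equation}
Let $p\in B\mathcal H$. Where $1-|\zeta|^2\geq1/2L$, we have
$|p/B|^2\leq2L\|p\|_{\mathcal H}^2$. Elsewhere, $dA\leq2\,d\mu/L$. Hence
\begin{equation}\label{eqn: bulk}
\|\sigma p\|_{L^2(D)}\leq CL\kappa_1^{-1/2}\|p\|_*.
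\end{equation}
So the $\kappa_1$ term of (\ref{eqn: first}) and the first variation of
$\Phi$ are both at most $\|p\|_*$. The $\psi$ term is at most $CL\|p\|_*$.
The total first variation vanishes, so
\begin{equation}\label{eqn: stationary}
|(p,P)_*|\leq CL\|p\|_*
\end{equation}
for all multiples $p$ of $B$ holomorphic near $\overline D$. Since $h$ has
finite area and $B\mathcal H$ has finite codimension, $P$ lies in
$\mathcal H$. Then (\ref{eqn: stationary}) holds on all of $B\mathcal H$.
Taking $p=P-\Xi$ and using $(P-\Xi,\Xi)=0$, we find
\begin{equation}\label{eqn: PXi}
\|P-\Xi\|_*\leq CL+\Big(\kappa\int|\sigma\Xi|^2d\mu\Big)^{1/2}.
\end{equation}

The function $\Xi/B$ is holomorphic outside $D$, including at infinity, and
$|B|\leq C$ on $D(1+1/k')$. So the $L^2$ norm of $\Xi$ on
$|\zeta|=1+1/k'$ is at most $C\|\Xi\|_{\mathcal H}$. Divide the support of
$\mu$ into $L$ equal sectors $S$. By Cauchy's estimates,
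\[
\int_D|(B\Xi)'|^2dA\leq Ck'\|\Xi\|_{\mathcal H}^2,\qquad
\sum_S\mu(S)(\osc_S\Xi)^2\leq C\kappa^4\|\Xi\|_{\mathcal H}^2.
\]
In particular, $\int|\Xi|^2d\mu\geq\frac12\|\Xi\|_{\mathcal H}^2$. Also,
$|B|^2\geq1-C\kappa^2$ on the support of $\mu$. Apply
Lemma~\ref{lem: stable} to the components of $B\Xi$:
\[
\int|B\Xi|^2\Theta\,d\mu\leq C\kappa\|\Xi\|_{\mathcal H}^2.
\]
Since $\Theta\geq\frac12\tr H-n$, we obtain
$\int|\sigma\Xi|^2d\mu\leq C\|\Xi\|_{\mathcal H}^2$. By (\ref{eqn: PXi}), it
remains to prove $\|\Xi\|_{\mathcal H}\leq L/\kappa$.

Suppose not. Then (\ref{eqn: PXi}) gives
$\int|P-\Xi|^2d\mu\leq C\kappa\|\Xi\|_{\mathcal H}^2$. Denote $\mu$-averages
over $S$ by $[\ \ ]_S$, and let $\ell^2=[\,|\Xi|^2]_S$. By summing the above
estimates, we find a sector on which
\[
\big[\,|B\Xi|^2\Theta\big]_S+\kappa^{-1/2}
\Big(\big[\,|P-\Xi|^2\big]_S+(\osc_S\Xi)^2+L^2\Big)\leq C\kappa^{1/2}\ell^2.
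\]
The first term is at least $-n\ell^2$. As $\kappa\to0$, we deduce:
\begin{enumerate}
\item[(i)] $\ell/L\to\infty$,
\item[(ii)] $\Xi/\ell$ is uniformly close on $S$ to a constant unit vector,
and hence $[\Theta]_S\leq o(1)$,
\item[(iii)] $\sigma^{-1}h'/\ell=P/(\zeta\ell)$ is uniformly close to a
constant unit vector on compact subsets of the interior of the sector,
rescaled by $L$.
\end{enumerate}
Tile all but an arbitrarily small proportion of $S$ by squares of side
$1/\ell$ lying in such a compact subset. The density of $\mu$ is nearly
constant on each square. By Proposition~\ref{prop: gain} and the bound
$\Theta\geq-n$, we have $[\Theta]_S\geq\delta/2$. This contradicts (ii). \qed

\vspace{10pt}
We fix $\kappa$ and complete the proof of Theorem~\ref{thm: extension} with
two variations.

Suppose $R<R_*$ along the sequence. Define $P_\epsilon$ and $\Xi_\epsilon$
from $h_\epsilon$ and $B_\epsilon$, so $\Xi_\epsilon\to\Xi$ near
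$\overline D$. Replace $R$ by $e^tR$, and vary $h_\epsilon$ in the direction
$\sigma_\epsilon\Xi_\epsilon$. In the coordinate $z$, the map $g$ then varies
by $\sigma_\epsilon(\Xi_\epsilon-P_\epsilon)$, which is divisible by
$B_\epsilon$. The jet conditions are therefore preserved. By
Theorem~\ref{thm: generic} and (\ref{eqn: bulk}), the variation of $\Phi$ is
at most 1. Minimality for $t\geq0$ gives
\[
C_2(k')^2\leq2|E'(\Xi)|+1\leq C(k')^2.
\]
The second inequality follows from Lemma~\ref{lem: speed}. For the $\kappa_1$
term of (\ref{eqn: first}), we write $\sigma\Xi=\zeta h'-\sigma(P-\Xi)$ and
use (\ref{eqn: bulk}). For $C_2$ large, we have a contradiction.

Suppose $x<1$ along the sequence. If $c_0=c_1$, this is absurd, so let $j>k$.
Write $B=\zeta^{k+i}B_0$. By Theorem~\ref{thm: generic},
$|B_0(0)|\geq e^{-CK}$. Inequality (\ref{eqn: Bsigma}) bounds $B_0\sigma$ in
$L^2$ by $e^{CK}$ on the region $|z|\geq r_0/2$. By tameness and the maximum
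principle, $B_0\sigma$ is bounded by $e^{CK}$ on $|z|\leq r_0/2$ as well.
Since $\det H=1$, we obtain $|\sigma(0)^{-1}|\leq e^{CK}$.

We can therefore move $x$ at unit speed by the variation
$\sigma\zeta^{j-1}B_0v$, or rather by its analogue at level $\epsilon$, for a
constant vector with $|v|\leq e^{CK}|c_1-c_0|$. By
Theorem~\ref{thm: generic}, formula (\ref{eqn: first}), and
Lemma~\ref{lem: speed}, the derivative of $\F$ is at most $e^{CK}|c_1-c_0|$.
For $C_3$ large, this is less than 1, contradicting minimality. The proof of
Theorem~\ref{thm: extension} is complete. \qed

\begin{cor}\label{cor: volume}
Suppose the reference disc has generic $k$-jet. There is a set of $k'$-jets
extending it, of volume at least $e^{-C(k')^2\lambda}$, each of which is the
jet of a small relative disc with $R=R_*$.
\end{cor}

\textsc{Proof:} For $k\leq j\leq k'$, let $\mathcal S_j$ be the set of
$j$-jets which extend the given $k$-jet and belong to a relative disc with
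$\F<\alpha A/50+j$. The set $\mathcal S_j$ is open, and $\mathcal S_k$ is a
point. By Theorem~\ref{thm: extension}, the fiber of $\mathcal S_{j+1}$ over
each point of $\mathcal S_j$ contains a ball of radius $e^{-C_3K}$. Hence
$\mathcal S_{k'}$ has volume at least $e^{-CKk'}$. A last application of
Theorem~\ref{thm: extension}, with $c_0=c_1$, gives $R=R_*$. \qed

\section{Construction of the entire curve}\label{sec: construction}

\textsc{Proof of Theorem \ref{thm: main}:} We first choose $\Lambda$ large in
terms of all the constants $C$. We then choose $\alpha$ small, and finally
$k_1$ large. Let
\[
k_j=\Lambda^{j-1}k_1,\qquad\lambda_j=(1+c)^{j-1}\lambda_1.
\]
Then $k_j\geq\max(\lambda_j,j)^{10}$ for all $j$. The corresponding numbers
$\eta_j$ have sum $\alpha^2\lambda_1(1+1/c)$. Since $c$ is proportional to
$\alpha$, we may assume the sum is less than $\lambda_1/10$.

Let ${\mathbb K}\subset\C$ be a countable field containing the local
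coordinates of $f(0)$. We construct reference discs $g_j$ for
$(k_j,\lambda_j)$ with the following properties:
\begin{enumerate}
\item[(i)] The $k_j$-jet of $g_j$ is generic and is extended by $g_{j+1}$.
\item[(ii)] The non-constant coefficients of the $k_j$-jet are algebraically
independent over ${\mathbb K}$.
\item[(iii)] The disc $g_j$ has $j$ circles. Their radii satisfy
$e^{\lambda_i/2}\leq r_{i,j}\leq e^{\lambda_i}$ and
\[
T_{g_{j+1}}(r_{i,j+1})\leq T_{g_j}(r_{i,j})+e^{-k_j/2}.
\]
\end{enumerate}

To start, choose fiberwise coordinates near the graph of $f$ over
$\overline D(e^{16\lambda_1})$ \cite[Theorem 1.2]{For}. Perturb $f$ by
$p(z)y(z)$. Here, $p$ is a fixed polynomial with divisor $\Sigma+[0]$, and
$y$ is a vector polynomial of degree less than $k_1-1$ with coefficients at
most $e^{-17k_1\lambda_1}$. The resulting maps have bounded area, and their
$k_1$-jets fill a volume at least $e^{-Ck_1^2\lambda_1}$. By
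Theorem~\ref{thm: generic}(i), we can choose $g_1$ with generic jet.
Condition (ii) excludes only a set of measure zero. For the circle, choose a
good radius in $[e^{\lambda_1-\eta_1},e^{\lambda_1}]$.

Given $g_j$, compare Corollary~\ref{cor: volume} with
Theorem~\ref{thm: generic}(i) for $(k_{j+1},\lambda_{j+1})$. By the choice of
$\Lambda$, we find a small relative disc on $D(e^{16\lambda_{j+1}})$ whose
$k_{j+1}$-jet is generic and satisfies (ii). Let $g_{j+1}$ be the underlying
map. Its area is at most
\[
\alpha k_j^2\lambda_j\leq\alpha k_{j+1}^2\lambda_{j+1}/\Lambda^2,
\]
as Definition~\ref{def: reference} requires. For $i\leq j$, choose a good
radius $r_{i,j+1}$ between $e^{-2\eta_j}r_{i,j}$ and $e^{-\eta_j}r_{i,j}$.
Choose the new radius between $e^{\lambda_{j+1}-\eta_{j+1}}$ and
$e^{\lambda_{j+1}}$. Lemma~\ref{lem: protect} gives (iii). The lemma also
shows that $g_{j+1}$ is within $e^{-k_j/3}$ of $g_j$ on
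$\overline D(r_{1,j+1})$. These errors have a small sum, so $g_{j+1}$ is a
reference disc.

By (iii) and (\ref{eqn: lift}), for all $j\geq i$,
\begin{equation}\label{eqn: growth}
T_{g_j}(e^{\lambda_i/2})\leq Ck_i^2\lambda_i^2.
\end{equation}
Thus the maps $g_j$ have uniformly bounded lifts on $D(e^{\lambda_i/2})$, all
with the same value at 0. A limit of these lifts, divided by the common zeros
of its components, defines a holomorphic map to $X$. Its Taylor series is
determined by (i). The limits for the various $i$ therefore define an entire
curve $g$, which satisfies (\ref{eqn: growth}). The convergence is uniform on
$\overline D$, so $g$ is tame. Since $k_{i+1}$ is a constant times a power of
$\lambda_i$, and $T_g$ is increasing, we have $T_g(r)=O((\log r)^a)$ with
\[
a=2+\frac{2\log\Lambda}{\log(1+c)}.
\]

Finally, suppose $g$ is not Zariski dense. Then the local coordinates
$G_1,\dots,G_n$ of $g$ satisfy a polynomial relation. For a relation of
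minimal degree, some partial derivative, say the last, has finite order $q$
along $g$. For $m>q$, the coefficient of $z^m$ in $G_n$ is then a rational
function of the coefficients of the relation, the earlier coefficients of
$G_n$, and the coefficients of the other $G_i$ up to order $m+q$. The
coefficients of $g$ up to order $m$ thus have transcendence degree at most
$(n-1)m+O(1)$ over ${\mathbb K}$. This contradicts (ii). \qed

\appendix
\section{The proof of the theorem on generic jets}\label{app: generic}

We replace the space of small relative discs by an algebraic variety in
$O(A)$ variables. Its degree is at most $C^A$. We then show that one missing
direction of deformation forces $k/2$ missing directions, which outweighs the
degree. The estimate of nearly critical values is in the spirit of Yomdin
\cite{Yom}. The use of congruences modulo the square of a Jacobian follows
Drinfeld \cite{Dri}. The degree of an algebraic set is the sum of the degrees
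of its irreducible components.

\begin{lemma}\label{lem: sard}
Let $Y$ be an algebraic subset of a Hermitian vector space of dimension $p$,
and let $\pi$ be a linear map to $\C^m$. Let $Y_r$ be the part of $Y$ in the
ball of radius $r$. Suppose the product of the $m$ singular values of
$\pi|_{TY}$ is at most $\mathsf j$ at the general points of $Y_{2r}$. Then
$\pi(Y_r)$ has volume at most
\[
C^{p+m}\,r^{2m}\,\mathsf j^2\deg Y.
\]
\end{lemma}

\textsc{Proof:} We may assume $Y$ is irreducible of dimension $l$ and
$\pi|_Y$ is dominant. Let $v_i$ be the volume of the unit ball in $\C^i$. The
volume of $Y_{2r}$ is at most $v_l(2r)^{2l}\deg Y$. By Lelong's inequality, a
fiber which meets $Y_r$ has volume at least $v_{l-m}r^{2(l-m)}$ in $Y_{2r}$.
The coarea formula completes the proof. \qed

\vspace{10pt}
Choose homogeneous polynomials $Q=(Q_1,\dots,Q_{N-n})$ vanishing on $X$ for
which
\[
\Delta=\det\big(\partial Q_i/\partial x_{n+j}\big)
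\]
is non-zero at $f(0)$. Let $C_4$ be a large constant, and let $d=O(A)$ be a
degree bound which will be specified below. Let $\mathcal V$ be the affine
variety of tuples
\[
v=(\widetilde F,q,J,\beta,U,\mathsf e,b,G)
\]
of polynomials satisfying $\widetilde F_0(0)=\mathsf e(0)=1$, $b(0)=0$, and
\begin{align*}
Q(\widetilde F)&=z^Mq^2J, &
\beta\widetilde F&\equiv\mathsf eU\mod z^M,\\
\mathsf e'&\equiv b'\mathsf e\mod z^{M-1}, &
\widetilde F_i&\equiv G_i\widetilde F_0\mod z^k\quad(1\leq i\leq n).
\end{align*}
Here $\widetilde F,q,J,\beta$ have degree at most $d$. The polynomials
$U,\mathsf e,b$ have degree less than $M$, and $G$ has degree less than $k$.

For $v\in\mathcal V$, let $\mathcal T_v$ be the space of solutions
$w=(V,S,\dot\beta,\dot U,\dot b,\dot G)$ of
\begin{equation}\label{eqn: linear}
\begin{aligned}
dQ(\widetilde F)V&=z^MqS,\\
\dot\beta\widetilde F+\beta V&\equiv\mathsf e(\dot U+\dot bU)\mod z^M,\\
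V_i-G_iV_0&\equiv\widetilde F_0\dot G_i\mod z^k.
\end{aligned}
\end{equation}
We allow $V,S,\dot\beta$ degree at most $3d$. The degree bounds for
$\dot U,\dot b,\dot G$ are those for $U,b,G$. A tangent vector to
$\mathcal V$ defines an element of $\mathcal T_v$, with
$S=2\dot qJ+q\dot J$. This element remains in $\mathcal T_v$ when we multiply
by $z^i$, $i<k$, and truncate $\dot U,\dot b,\dot G$.

We next define norms. Consider the functions on a circle which are bounded by
$k^{5/2}$ and are $k^{5/2}$-Lipschitz in the angle. They can be approximated
within $k$ by a set of $e^{Ck^{3/2}}$ step functions. A \textbf{system of
weights} consists of:
\begin{enumerate}
\item[(i)] at most $k^{1/10}$ circles $\gamma_i$ with radii in $[1,\rho_1]$,
each with a step function bounded below by $-C_0A\lambda-k$,
\item[(ii)] a circle $\Gamma_1$ with radius in $[\rho_5,\rho_6]$ and step
functions $u_1,u_3$,
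\item[(iii)] a circle $\Gamma_2$ with radius in $[\rho_9,\rho_{10}]$ and a
step function $u_2$.
\end{enumerate}
The logarithms of the radii lie in $k^{-5}\Z$. There are at most $e^A$
systems. Define $\|U\|_u$ by (\ref{eqn: norm}), with the step functions in
place of $\log|F^0|$. Inequality (\ref{eqn: mult}) holds for $\|\ \|_u$ as
well. Let
\begin{multline*}
\|w\|^2=\oint_{\Gamma_1}\big(e^{-2u_1}|V|^2+e^{-2u_3}|\dot\beta|^2\big)
+\oint_{\Gamma_2}\big(e^{-2u_2}|V|^2+e^{2C_4A\lambda}|S|^2\big)\\
+\|\dot U\|_u^2+\oint_{|z|=\rho_2}|\dot b|^2+\oint_{|z|=r_0}|\dot G|^2,
\end{multline*}
and let
\[
\|v\|^2=\|(\widetilde F,J,\beta,U,b,G)\|^2+\oint_{\Gamma_2}|q|^2.
\]

A point $v$ is \textbf{critical} if there is a linear form $\xi$ on $\C^n$,
with largest coordinate equal to 1, such that
\begin{equation}\label{eqn: critical}
|\xi(y)|\leq e^{-K}\|w\|\quad\text{for all }w\in\mathcal T_v
\text{ with }\dot G=z^{k-1}y.
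\end{equation}
A $k$-jet $G$ is \textbf{generic} if there is no system of weights for which
$G$ belongs to a critical point with $\|v\|\leq e^{C_5k\lambda}$. The
constant $C_5$ is specified below.

\vspace{10pt}
\textsc{Proof of Theorem \ref{thm: generic}(i):} Fix the system of weights,
the index of the largest coordinate of $\xi$, and the $j$-jet of $G$. By the
Hahn-Banach theorem, (\ref{eqn: critical}) means that
$\xi(y)=e^{-K}\varphi(w)$ on the subspace in question, for a linear form
$\varphi$ of norm at most 1. We express this identity by Lagrange multipliers
for the linear equations (\ref{eqn: linear}) and
$\dot G\equiv0$ modulo $z^{k-1}$.

We obtain an affine variety in $O(A)$ variables defined by equations of
bounded degree. Project away $\mathsf e$ and the multipliers, and let $Y$ be
the closure of the image. By B\'ezout's inequality, $\deg Y\leq C^A$. The
jets to be estimated lie in $\pi(Y_r)$, where $r=e^{Ck\lambda}$ and $\pi$
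records the $n(k-j)$ free coefficients of $G$.

A tangent vector $\mathsf t$ at a general point of $Y_{2r}$ lifts to the
variety before projection. Thus $\mathsf t$ defines $w\in\mathcal T_v$, with
$\|w\|\leq e^{Ck\lambda}\|\mathsf t\|$. Suppose $\dot G=z^iy+O(z^{i+1})$. We
apply the identity for $\xi$ to $z^{k-1-i}w$ and use (\ref{eqn: mult}):
\[
|\xi(y)|\leq e^{Ck\lambda-K}\|\mathsf t\|,\qquad
|y|\leq r_0^{-k}\|\mathsf t\|.
\]
Filter the tangent space by the order of vanishing of $\dot G$. Then $\pi$ is
block triangular with $k-j\geq k/2$ blocks. In each block, the product of the
singular values is at most $e^{Ck\lambda-K}$. By Lemma~\ref{lem: sard}, the
volume of $\pi(Y_r)$ is at most
\[
e^{Ck^2\lambda-Kk}=e^{(C-\Lambda)k^2\lambda}.
\]
Summing over the choices changes only $C$. \qed

\vspace{10pt}
\textsc{Proof of Theorem \ref{thm: generic}(ii):} We first attach a point of
$\mathcal V$ to a small relative disc with normalized lift $F$. Choose
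$\Gamma_1$ and $\Gamma_2$ good for $\beta$ and the components of $F$. Choose
step functions approximating $\log|F^0|$ on the $\gamma_i$, $\log|F|$ on
$\Gamma_1$ and $\Gamma_2$, and $\log|\beta|$ on $\Gamma_1$.

Let $q=\prod\frac{z-z_i}{2\rho_{12}}$, over the zeros of $\Delta(F)$ in
$D(\rho_{12})$. By Lemma~\ref{lem: cartan}, $\deg q\leq CA$ and
\begin{equation}\label{eqn: unit}
|q/\Delta(F)|\leq e^{CA\lambda}\quad\text{on }D(\rho_{11}).
\end{equation}
Let $\widetilde F$ be the Hermite interpolant of $F$ at the zeros of
$z^{M+d'}q^2$. Cauchy's formula on $|z|=\rho_{14}$ shows
\[
\big|(F-\widetilde F)/z^Mq^2\big|\leq e^{CA\lambda-4d'\lambda}
\quad\text{on }\overline D(\rho_{10}).
\]
We take $d'$ to be a large multiple of $A$, depending on $C_4$. Since
$Q(F)=0$, we have $Q(\widetilde F)=z^Mq^2J$ with $|J|\leq e^{-C_4A\lambda}$
on $\Gamma_2$. All the degrees are $O(A)$, which fixes $d$. Let
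$\mathsf e=j^Me^b$, and let $G$ be the jet of $g$. By
Lemma~\ref{lem: protect}, the resulting point $v$ has norm at most
$e^{Ck\lambda}$, which fixes $C_5$.

Since $G$ is generic, $v$ is not critical. By duality, there are
$w_1,\dots,w_n\in\mathcal T_v$ of norm at most $Ce^K$ whose components
$\dot G$ are $z^{k-1}$ times the standard basis of $\C^n$.

We correct the component $V$ of each $w_l$ to an exact tangent field. On the
disc bounded by $\Gamma_2$, we have
\[
dQ(F)V=z^MqS',\qquad|S'|\leq e^{-C_4A\lambda/2}.
\]
By Cramer's rule, we can change the last $N-n$ components of $V$ to obtain
$dQ(F)V=0$. By (\ref{eqn: unit}), the correction is holomorphic, divisible by
$z^M$, and bounded by $e^{(C-C_4/2)A\lambda}$. For $C_4$ large, it is smaller
than $|F|$ on $\Gamma_1$ and $\Gamma_2$. The corrected field $V_l$ is tangent
to the cone over $X$ where $\Delta(F)\neq0$, and hence everywhere. The last
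two equations of (\ref{eqn: linear}) hold with $F$ in place of
$\widetilde F$.

The fields $V_l$ define holomorphic sections $\tau_l$ of $g^*T_X$ vanishing
to order $k-1$ at 0, with $\oint_{\Gamma_2}|\tau_l|^2\leq e^{CK}$. The
holomorphic function
\[
u=z^{-n(k-1)}\,\Omega(\tau_1,\dots,\tau_n)
\]
has $|u(0)|\geq1/C$ and $\oint_{\Gamma_2}\log^+|u|\leq CK$. Let $Z$ be the
divisor of $u$ in $D(\rho_8)$. Lemma~\ref{lem: cartan}(i) gives the required
bounds on $Z$.

Let $s$ be a section vanishing on $Z+(k+i)[0]$, with $\|s\|=1$. Since
$\Gamma_2$ is good, the mean value inequality gives $|s|\leq k^C$ on
$\Gamma_2$. Write $s=\sum y_l\tau_l$. By Cramer's rule and
Lemma~\ref{lem: cartan}(i), the functions $y_l$ are holomorphic on
$D(\rho_8)$ and bounded by $e^{CK}$ on $D(\rho_7)$. They vanish to order
$i+1$ at 0. Hence
\begin{equation}\label{eqn: y}
|y_l|\leq e^{CK-i\lambda}\quad\text{on }\overline D(\rho_6).
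\end{equation}

We now define the variation of the relative disc. Write
$\sum y_l\dot\beta_l=\dot\beta+y\beta$, where $\dot\beta$ is a polynomial of
degree at most $\deg\beta$, the function $y$ is holomorphic on $D(\rho_8)$,
and both vanish at 0. Vary $\beta$ by $\dot\beta$. Choose lifts of $g_t$ with
derivative $\sum y_lV_l+yF$, and vary $b$ by $j^M\sum y_l\dot b_l$. By
(\ref{eqn: linear}), the derivative of $U$ is $j^M\sum y_l\dot U_l$. By
(\ref{eqn: mult}) and (\ref{eqn: y}),
\begin{equation}\label{eqn: Udot}
e^k\|\partial_tU\|_0
+\Big(\oint_{|z|=\rho_2}|\partial_tb|^2\Big)^{1/2}\leq e^{CK-i\lambda}.
\end{equation}

It remains to consider the integrals in the definition of $\phi_m$. The
function
\[
\vartheta=\partial_t\log|\beta F|^2
=\sum_ly_l\Big(\frac{\dot\beta_l}\beta
+\frac{\langle V_l,F\rangle}{|F|^2}\Big)
\]
has $\oint_{\Gamma_1}|\vartheta|\leq e^{CK-i\lambda}$. Outside $\Gamma_1$, we
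have $|\bar\partial\vartheta|\leq C|s||g'|$. By Stokes' theorem, the
derivatives of $\int z^{-m}\log|\beta F|^2d\nu$ with respect to both $t$ and
$\bar t$ are at most
\[
\rho_5^{-m}\big(e^{CK-i\lambda}+C\sqrt A\big).
\]
The mixed second derivative is at most $C\rho_6^{-m}$. Only indices $m\geq k$
occur in $\Phi$, and $(\rho_2/\rho_5)^k=e^{-3k\lambda}$. Finally, $U$ and $b$
are holomorphic in $t$, and $\Phi\leq A$. These bounds and (\ref{eqn: Udot})
give the two required inequalities. \qed

\end{document}
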